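\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}

\title{Twisted Dirac determinants and Coleman's phase transition\\ in the massive Schwinger model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

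\begin{abstract}
For the massive Schwinger model (quantum electrodynamics in two dimensions), in its bosonic form and in the continuum limit, we prove the existence of the phase transition at $\theta=\pi$ predicted by Coleman in 1976. There is a critical ratio $r_c\in(0,\infty)$ of fermion mass to charge below which the spontaneous electric field vanishes and above which it does not.

At weak coupling we determine the phase diagram for all $\theta$. Away from $\theta=\pi$ the vacuum energy is smooth and the ground state is unique and gapped. At $\theta=\pi$ there are exactly two asymptotically degenerate ground states, a gap above them, and a positive kink energy. The spontaneous field tends to half a unit of charge in the weak coupling limit.

The proof identifies the massless sine-Gordon partition function on a torus, at the free fermion point, with an average of renormalized determinants of twisted Dirac operators. This controls the gauge theory on one large torus, and reflection positivity carries the information to infinite volume.
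\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The massive Schwinger model describes a Dirac fermion of mass $m>0$ and charge $g>0$ coupled to a $U(1)$ gauge field in two dimensions. It is the standard simple example of a gauge theory with confinement and a vacuum angle $\theta$, which here amounts to a background electric field $g\theta/2\pi$. Its bosonic form \cite{CJS,FS} is the formal path integral
\begin{equation}\label{e:formal}
 \exp\Big[-\int_{\R^2}\Big(\frac1{8\pi}|\nabla\varphi|^2+\frac{g^2}{8\pi^2}(\varphi-\theta)^2-\mathrm{const}\cdot m\,{:}\cos\varphi{:}\Big)dx\Big]\,d\varphi .
\end{equation}
The electric field is $F=g(\theta-\varphi)/2\pi$. Since $\varphi/\sqrt{4\pi}$ is canonically normalized, \eqref{e:formal} is the massive sine-Gordon model at the free fermion point $\beta=4\pi$.

At $\theta=\pi$ the model is invariant under charge conjugation $F\mapsto-F$. Coleman \cite{Col} predicted that this symmetry is unbroken for small $m/g$ and spontaneously broken for large $m/g$. In the latter regime, called weak coupling, there should be two vacua with $F\approx\pm g/2$, joined by massive kinks (his ``half-asymptotic particles''), and the vacuum energy should have a cusp at $\theta=\pi$. Numerically the transition occurs at $m/g=0.3335(2)$ \cite{BSBH}; see \cite{DGPS} for a recent account. The strong coupling regime has been understood rigorously since the work of Fr\"ohlich and Seiler \cite{FS}. As far as we know, the existence of the broken phase has not been proved.

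The potential in \eqref{e:formal} is a double well when $\theta=\pi$ and $m/g$ is large, but this is not a semiclassical limit. By scaling it is the limit $g\to0$ at $m=1$, in which the fluctuations inside a well stay of order one. Moreover, at $\beta=4\pi$ the measure is locally singular with respect to the free field, and at $\theta=\pi$ the cosine has the wrong sign for Ginibre's inequalities.

What replaces the semiclassical approximation for us is an idea of Bauerschmidt, Mason and Webb \cite{BMW}, which builds on \cite{BW}. They identify observables of the massless sine-Gordon model that lie outside the Bosonization dictionary with renormalized determinants of \emph{twisted} Dirac operators, by matching Taylor coefficients in the coupling constant and continuing analytically. Their twists are around points of the plane, and their observables are fractional charge correlations. We twist around the two cycles of a torus, and our observable is the partition function, including its term of order one. That term counts the phases of the model.

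\subsection{The model and main results}

We define \eqref{e:formal} through a lattice of spacing $\epsilon>0$. For $\varphi:\Z_a\times\Z_b\to\R$ let
\begin{equation}\label{e:action}
 H(\varphi)=\frac1{8\pi}\sum_{xy}(\varphi_x-\varphi_y)^2+\sum_x\Big[\frac{g^2\epsilon^2}{8\pi^2}(\varphi_x-\theta)^2-2c_*m\epsilon\cos\varphi_x\Big],
 \qquad Z_{a,b}(\theta)=\int e^{-H(\varphi)}\,d\varphi .
\end{equation}
The first sum is over nearest neighbor edges. The constant is $c_*=\sqrt2e^{\gamma}/\pi$, with $\gamma$ the Euler--Mascheroni constant; it makes $m$ the fermion mass. For the square torus of side $L=n\epsilon$ we write $Z_n=Z_{n,n}$ and denote the expectation by $\avg{\cdot}_\theta$. The \emph{vacuum energy density} and the \emph{spontaneous electric field} are
\begin{equation}\label{e:energy}
 \cE(\theta)=-\lim_{L\to\infty}\ \lim_{n\to\infty,\ \epsilon=L/n}\ \frac1{L^2}\log\frac{Z_n(\theta)}{Z_n(0)},
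 \qquad F_*=\frac{2\pi}{g}\,\cE'(\pi-).
\end{equation}
The slope of $\cE$ jumps by $gF_*/\pi$ at $\theta=\pi$. Thus $F_*>0$ means that there is a first order transition in $\theta$ at which charge conjugation is spontaneously broken.

\begin{theorem}\label{thm:transition}
For all $m,g>0$ the limits in \eqref{e:energy} exist. The function $\cE$ is even and $2\pi$-periodic, and $g^2\theta^2/8\pi^2-\cE(\theta)$ is convex. The ratio $F_*/g$ is a nondecreasing function of $m/g$ alone, and there is $r_c\in(0,\infty)$ such that
\begin{equation}
 F_*=0\quad\text{if }m/g<r_c,\qquad F_*>0\quad\text{if }m/g>r_c .
\end{equation}
Moreover, $F_*/g\to\frac12$ as $m/g\to\infty$.
\end{theorem}

Our second result describes the weak coupling regime. The transfer matrix $T_a$ on $L^2(\R^a)$ has kernel $\exp[-\frac12V(\varphi)-\frac1{8\pi}|\varphi-\varphi'|^2-\frac12V(\varphi')]$, where $V$ collects the terms of \eqref{e:action} within one row. It is a positive trace class operator and $Z_{a,b}=\Tr T_a^b$. Let $E_0<E_1\le E_2\le\cdots$ be the eigenvalues of $-\epsilon^{-1}\log T_a$, the Hamiltonian on a circle of length $L=a\epsilon$. For $\theta=\pi$ the action is even in $\psi=\varphi-\pi$, so one can also take $\psi$ antiperiodic around the circle. This forces a kink. We denote the ground state energy in that case by $E_0^-$. Finally, $\bar F$ is the mean of $F$ over the square torus.

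\begin{theorem}\label{thm:weak}
For every $\delta>0$ there is $r_0<\infty$ such that the following hold if $m/g\ge r_0$.

\smallskip\noindent(i) $\cE$ is infinitely differentiable on $(-\pi,\pi)$.

\smallskip\noindent
Furthermore, there are $\epsilon_0>0$ and finite lengths $L_\theta$, $\theta\in(-\pi,\pi]$, such that for all $\epsilon,L\in2^{\Z}$ with $\epsilon\le\epsilon_0$ and $L\ge L_\theta$:

\smallskip\noindent(ii) If $|\theta|<\pi$, then $E_1-E_0\ge1/L_\theta$.

\smallskip\noindent(iii) If $\theta=\pi$, then
\begin{equation}
 E_1-E_0\le L^{-1}e^{-L/L_\pi},\qquad E_2-E_0\ge1/L_\pi,\qquad E_0^--E_0\ge1/L_\pi .
\end{equation}

\noindent(iv) If $\theta=\pi$, then the symmetric random variable $\bar F$ satisfies $\avg{\,\big||\bar F|-g/2\big|\,}_\pi\le\delta g$.
\end{theorem}

The threshold $r_0$ does not depend on $\theta$. Thus at weak coupling $\theta=\pi$ is the only transition point.

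\begin{remark}
We take the bosonic form as the definition of the model and do not compare it with lattice fermions. We make no claim about the behavior at $m/g=r_c$, which is predicted to be that of the critical Ising model. The gap bounds are uniform in the cutoff and the volume but are not sharp.
\end{remark}

\subsection{Application to the vacuum energy and the string tension}

Theorem~\ref{thm:transition} implies Coleman's weak coupling formula for the vacuum energy.

\begin{corollary}
Uniformly in $\theta$, as $m/g\to\infty$,
\begin{equation}
 \cE(\theta)=\frac{g^2}{8\pi^2}\Big(\min_{k\in\Z}(\theta-2\pi k)^2+o(1)\Big).
\end{equation}
In particular, the string tension $\cE(2\pi q)$ of external charges $\pm qg$ is $\frac12g^2(\operatorname{dist}(q,\Z)^2+o(1))$.
\end{corollary}

\begin{proof}
The function $g^2\theta^2/8\pi^2-\cE(\theta)$ is even and convex and vanishes at $0$. Its left derivative at $\pi$ is $\frac g{2\pi}(\frac g2-F_*)=o(g^2)$.
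\end{proof}

\subsection{Further references}

\paragraph{Sine-Gordon model}
For small $m/g$, in addition to \cite{FS}, there are the infinite-volume construction of \cite{GM} and the log-Sobolev inequality of \cite{BB}. We use the latter to show $r_c>0$. The case $g=0$ on the plane is the subject of \cite{BW,BMW}. Our ultraviolet estimates are an instance of the method of Brydges and Kennedy \cite{BK}, as developed on the lattice in \cite{BB,BH} and for renormalized partition functions in \cite{BW,BMW}. The classical proof of symmetry breaking for a continuum field, due to Glimm, Jaffe and Spencer \cite{GJS}, concerns a semiclassical regime.

\paragraph{Determinants on the torus}
The determinantal structure of the Coulomb gas at $\beta=4\pi$ in an external potential goes back to Gaudin and to Cornu and Jancovici, see \cite{CJ}. Frobenius' determinant was applied to doubly periodic plasmas in \cite{For}. Averages over flat connections are familiar from the massless Schwinger model on a torus \cite{SW}.

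\paragraph{Finite-size criteria}
We use the chessboard estimate \cite{FILS} and the box doubling criterion for a spectral gap of \cite[Section~2]{OAI}, restated as Lemma~\ref{lem:doubling}. Extensions of such criteria, including to nearly degenerate ground states, are given in \cite{Gro}. We handle the degeneracy at $\theta=\pi$ by summing over periodic and antiperiodic boundary conditions, which is the usual $\Z_2$ orbifold construction.

\subsection{Outline}

In Section~\ref{sec:det} we treat $g=0$. We prove the determinant formula and deduce the asymptotics of the partition function and of the two-point function as $mL\to\infty$.

In Section~\ref{sec:torus} we turn on the charge, keeping $gL$ fixed while $mL\to\infty$. This requires the laws of the zero mode and of the Wick square of the field, which are not fermion bilinears. We obtain them by comparing tori of different sizes.

In Section~\ref{sec:infvol} we pass from one such torus to all larger ones, and Section~\ref{sec:proofs} completes the proofs. Appendix~\ref{app:uv} contains the ultraviolet estimates.

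\subsection{Notation}

On a square torus the model depends only on $n$, $\theta$ and
\[
 \mu=mL,\qquad \kappa=(gL/2\pi)^2 .
\]
We identify $\Z_n^2$ with the grid $\Omega_n$ of mesh $1/n$ in $\Omega=(\R/\Z)^2$, and $\R^2$ with $\C$. Integrals over $\Omega_n$ refer to the normalized counting measure, and kernels on $\Omega_n^k$ are regarded as piecewise constant functions on $\Omega^k$. We put $\bar\varphi=\int\varphi$ and $\hat\varphi(p)=\int e^{-ip\cdot x}\varphi$, where $p\in2\pi\Z^2\cap(-\pi n,\pi n]^2$. The Laplacian $-\Delta_n$ on $\Omega_n$ has eigenvalues $\omega_n(p)=4n^2\sum_i\sin^2(p_i/2n)\asymp|p|^2$. We write $G$ for the mean zero Green's function of $-\Delta$ on $\Omega$, and $\eta=\eta(i)$ for the value of Dedekind's function. Constants $c,C$ may change from line to line.

\section{Massive Bosonization on the torus}\label{sec:det}

For $M>0$ let $\varphi$ be the centered Gaussian field on $\Omega_n$ with covariance $4\pi(-\Delta_n+M^2)^{-1}$. For $M=0$ use this covariance on the nonzero modes, and let $\bar\varphi$ be independent and uniform on $[0,2\pi)$. For $\mu\in\C$ and $u:\Omega\to\C$ define
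\begin{equation}
 \Xi_n(\mu,u|M)=\E\exp\Big[c_*\mu n\int(e^{i\varphi+u}+e^{-i\varphi-u})\Big].
\end{equation}
The following proposition is proved in Appendix~\ref{app:uv}.

\begin{proposition}\label{prop:uv}
(i) Let $M\ge0$. Then $n^{-\mu^2/2\pi}\Xi_n(\mu,u|M)$ is bounded uniformly in $n$ on bounded sets of $(\mu,u)\in\C\times C^{1/2}(\Omega)$, and it has a limit $\Xi(\mu,u|M)$ as $n\to\infty$. The limit is continuous in $(\mu,M)\in\C\times(0,\infty)$.

\smallskip\noindent(ii) Let $M=0$. For $k\ge3$ and $\sigma_j=\pm1$, the joint cumulant of the $k$ variables $c_*ne^{i\sigma_j\varphi(x_j)}$ converges in $L^1(\Omega^k)$. The function $w_n(x)=(c_*n)^2\E e^{i\varphi(x)-i\varphi(0)}$ is bounded by $C|x|^{-2}$ and converges for $x\neq0$ to $w(x)$, the multiple of $e^{4\pi G(x)}$ with $w(x)\sim(2\pi|x|)^{-2}$ as $x\to0$.
\end{proposition}

By Vitali's theorem, derivatives in $\mu$ and along complex lines in $u$ converge as well.

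For $\alpha\in[-\pi,\pi]^2\setminus\{0\}$, consider the Dirac operator on $\Omega$ twisted by the phases $e^{i\alpha_1},e^{i\alpha_2}$ around the two cycles. After a gauge transformation its chiral part is $-2i\bar\partial+\alpha$ acting on periodic functions, where $\bar\partial=\frac12(\partial_1+i\partial_2)$. The inverse $K_\alpha$ is the Fourier multiplier $(k+\alpha)^{-1}$, $k\in2\pi\Z^2\subset\C$. It lies in the Schatten classes of all orders $r>2$, and we denote its kernel by $s_\alpha(x-y)$. For smooth $u$ we define the renormalized determinant with chiral masses $\mu e^{\pm u}$ by
\begin{align}
 D_\alpha(\mu,u)&={\det}_2\big(1+\mu^2e^{u}K_\alpha e^{-u}K_\alpha^*\big)\,e^{\mu^2\tau_\alpha(u)},\\
 \tau_\alpha(u)&=c_0+\iint\big(|s_\alpha(x-y)|^2e^{u(x)-u(y)}-w(x-y)\big)\,dx\,dy .
\end{align}
See \cite{Sim05} for ${\det}_2$. The integrand is $O(|x-y|^{-1})$ by \eqref{e:s} below. The constant is $c_0=\lim_n(\int w_n-\frac1{2\pi}\log n)$, which is the coefficient of $\mu^2$ in $\Xi(\mu,0|0)$.

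\begin{proposition}\label{prop:det}
For $\mu\in\C$ and smooth $u:\Omega\to\C$,
\begin{equation}\label{e:det}
 \Xi(\mu,u|0)=\sqrt2\,\eta^2\int_{[-\pi,\pi]^2}e^{-4\pi G(\alpha/2\pi)}D_\alpha(\mu,u)\,\frac{d\alpha}{(2\pi)^2}.
\end{equation}
The integrand is bounded uniformly in $\alpha$ on bounded sets of $(\mu,u)\in\C\times C^1(\Omega)$.
\end{proposition}

Let $Z_n^0(\mu)$ be the integral of $e^{-H}$, with $g=0$, over $\{\bar\varphi\in[0,2\pi)\}$. Let $\avg{\cdot}^0$ be the corresponding expectation, and put $Q=\int(\varphi-\bar\varphi)^2$.

\begin{proposition}\label{prop:massless}
There are constants $c_1,c_2,c_3$ such that the following hold for $\mu>0$, with
\[
 \mathsf p(t)=c_1+\frac{t^2}{2\pi}\log\frac1t+c_2t^2,\qquad \mathsf q(t)=2\log\frac1t+c_3,\qquad Y=Q-\mathsf q(\mu/n).
\]
(i) The limit $\lim_n[\log Z^0_n(\mu)-n^2\mathsf p(\mu/n)]$ exists, and it tends to $0$ as $\mu\to\infty$.

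\smallskip\noindent(ii) For $p\ne0$ and $\mu\ge1$, one has $\lim_n\avg{|\hat\varphi(p)|^2}^0\le C\mu^{-2}$.

\smallskip\noindent(iii) The limit $\lim_n\avg{Y}^0$ exists, and it tends to $0$ as $\mu\to\infty$.

\smallskip\noindent(iv) For $k\in\Z$ one has $\avg{\cos k\bar\varphi}^0\ge0$. For real $f$ with $\int f=0$,
\begin{equation}\label{e:gaussdom}
 \avg{e^{\int f\varphi}}^0\le\exp\Big[2\pi\int f(-\Delta_n)^{-1}f\Big].
\end{equation}
\end{proposition}

Since $\mu/n=m\epsilon$, the term $n^2\mathsf p(\mu/n)$ is proportional to the volume. The point of (i) is that no constant term remains.

\subsection{Average over the twist -- proof of Proposition~\ref{prop:det}}

Expanding the exponential, only neutral terms survive, and
\begin{equation}\label{e:gas}
 \Xi_n(\mu,u|0)=\sum_{k\ge0}\frac{\mu^{2k}}{k!^2}\int W_n(x;y)\prod_{i=1}^ke^{u(x_i)-u(y_i)}\,dx\,dy,
\end{equation}
where
\[
 W_n(x;y)=\frac{\prod_{i,j}w_n(x_i-y_j)}{\prod_{i<j}w_n(x_i-x_j)w_n(y_i-y_j)} .
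\]
Let $W$ be defined in the same way from $w$.

\begin{lemma}\label{lem:frob}
The measure $\nu(d\alpha)=\sqrt2\eta^2e^{-4\pi G(\alpha/2\pi)}d\alpha/(2\pi)^2$ is a probability measure on $[-\pi,\pi]^2$, and for distinct points
\begin{equation}
 W(x;y)=\int\big|\det(s_\alpha(x_i-y_j))_{i,j=1}^k\big|^2\,\nu(d\alpha).
\end{equation}
\end{lemma}

\begin{proof}
Let $\vartheta(z)=-i\sum_{j\in\Z}(-1)^je^{-\pi(j+1/2)^2+2\pi i(j+1/2)z}$ be the odd theta function. It satisfies $\vartheta(z+1)=-\vartheta(z)$ and $\vartheta(z+i)=-e^{\pi-2\pi iz}\vartheta(z)$. The function $N(z)=|\vartheta(z)|^2e^{-2\pi(\im z)^2}$ is doubly periodic, and the classical formula for $G$ reads $N=\eta^2e^{-4\pi G}$. Hence $w=|\vartheta'(0)|^2/(4\pi^2N)$. Parseval's identity in the real part of $z$ gives $\int_\Omega N=\int_\R e^{-2\pi y^2}dy=1/\sqrt2$, so $\nu$ has mass one.

With $v=i\alpha/2\pi$,
\begin{equation}\label{e:s}
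 s_\alpha(x)=\frac{i\vartheta'(0)}{2\pi}\,e^{2\pi iv\im x}\,\frac{\vartheta(x+v)}{\vartheta(x)\vartheta(v)} .
\end{equation}
Indeed, the right-hand side is doubly periodic, is annihilated by $-2i\bar\partial+\alpha$ away from $0$, and has the singularity $i/(2\pi x)$. Put $d=\sum_i(x_i-y_i)$. Frobenius' identity \cite{Fro} states that
\[
 \det\Big(\frac{\vartheta(x_i-y_j+v)}{\vartheta(x_i-y_j)\vartheta(v)}\Big)
 =\frac{\vartheta(v+d)}{\vartheta(v)}\,\frac{\prod_{i<j}\vartheta(x_i-x_j)\vartheta(y_j-y_i)}{\prod_{i,j}\vartheta(x_i-y_j)} .
\]
Take the squared modulus and express $|\vartheta|^2$ through $N$. For charges $\sigma_i=\pm1$ of sum zero, $\sum_{i<j}\sigma_i\sigma_j(t_i-t_j)^2=-(\sum_i\sigma_it_i)^2$. Therefore the Gaussian factors cancel and
\[
 N(v)\,|\det(s_\alpha(x_i-y_j))|^2=N(v+d)\,W(x;y).
\]
Integrate over $v\in\Omega$ and use $G(iz)=G(z)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
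Multiplying \eqref{e:gas} by $\exp[-\mu^2\iint w_n(x-y)e^{u(x)-u(y)}]$ gives a series $\tilde\Xi_n$ of the same form, with kernels
\begin{equation}\label{e:tilde}
 \tilde W_n(x;y)=\sum_{\mathfrak m}\ \prod_{(i,j)\in\mathfrak m}(-w_n(x_i-y_j))\;W_n(\text{unmatched points}).
\end{equation}
The sum is over partial matchings of the $x_i$ with the $y_j$. The cumulants of single points and of equally charged pairs vanish, and that of a neutral pair is $w_n$. Thus $\tilde W_n$ is the sum, over partitions into blocks of size at least three, of products of cumulants. By Proposition~\ref{prop:uv} it converges in $L^1$, and the limit $\tilde W$ is given by \eqref{e:tilde} with $w,W$ in place of $w_n,W_n$. Hence
\[
 \tilde\Xi=\Xi(\mu,u|0)\exp\Big[-\mu^2c_0-\mu^2\iint w(x-y)(e^{u(x)-u(y)}-1)\Big]
\]
is an entire function of $\mu$ whose series has the kernels $\tilde W$.

Let $\tilde D_\alpha$ be $D_\alpha$ times the same exponential. With $A=e^uK_\alpha e^{-u}K_\alpha^*$ and for small $\mu$,
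\[
 \log\tilde D_\alpha=\mu^2\iint(|s_\alpha|^2-w)(x-y)e^{u(x)-u(y)}+\sum_{j\ge2}\frac{(-1)^{j-1}}{j}\mu^{2j}\Tr A^j .
\]
For $j\ge2$, the trace is an integral over a loop of $2j$ propagators, absolutely convergent by Young's inequality. On the other hand, expanding both determinants writes $|\det(s_\alpha(x_i-y_j))|^2$ as a sum over decompositions of the points into alternating loops, a loop of length $2j$ having sign $(-1)^{j-1}$. The operation \eqref{e:tilde}, performed with $w$, replaces $|s_\alpha|^2$ by $|s_\alpha|^2-w$ in each loop of length two. So $\tilde D_\alpha$ has integrable kernels $\tilde W^\alpha$, obtained from $|\det s_\alpha|^2$ by this operation. Lemma~\ref{lem:frob} gives $\tilde W=\int\tilde W^\alpha\nu(d\alpha)$ almost everywhere.

It remains to control $\alpha\to0$. Write $s_\alpha=s'_\alpha+1/\alpha$. By \eqref{e:s}, $s_\alpha'(x)-i/(2\pi x)$ is bounded on $[-\frac12,\frac12]^2$ uniformly in $\alpha$. The Schatten norms of the operator with kernel $s'_\alpha$ are also uniformly bounded. Replace $s_\alpha$ by $s'_\alpha+z$ and $\overline{s_\alpha}$ by $\overline{s'_\alpha}+z'$ throughout. Adding a constant to all entries of a matrix is a rank one perturbation, so $\tilde W^\alpha$, and hence $\tilde D_\alpha$, is affine in each of $z$ and $z'$. For $z,z'\in\{0,1\}$, both $\|\tilde W^\alpha\|_{L^1}$ and $|\tilde D_\alpha|$ are bounded uniformly in $\alpha$. At $z=\overline{z'}=1/\alpha$ they are therefore $O(|\alpha|^{-2})$, while the density of $\nu$ is $O(|\alpha|^2)$. Thus $\int\tilde D_\alpha\,\nu(d\alpha)$ is entire, and by Fubini's theorem it has the same Taylor series as $\tilde\Xi$.
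\end{proof}

\subsection{Large mass asymptotics -- proof of Proposition~\ref{prop:massless}}

Sums over $k$ range over $2\pi\Z^2$. We use the Poisson summation formula
\begin{equation}\label{e:theta}
 \Theta_t(\alpha):=\sum_ke^{-t|k+\alpha|^2}=\frac1{4\pi t}\sum_{j\in\Z^2}e^{-|j|^2/4t+i\alpha\cdot j},
 \qquad|4\pi t\,\Theta_t(\alpha)-1|\le C(1+t)e^{-1/4t}.
\end{equation}

\step{Proof of item (i)}
The difference $s_\alpha-s_{\alpha'}$ is bounded and $s_\alpha+s_{\alpha'}$ is integrable. Parseval's identity (with Fej\'er means) therefore gives $\tau_\alpha(0)-\tau_{\alpha'}(0)=\sum_k(|k+\alpha|^{-2}-|k+\alpha'|^{-2})$. Hence, with $c$ independent of $\alpha$,
\begin{align*}
 \log D_\alpha(\mu,0)&=c\mu^2+\sum_k\Big[\log\Big(1+\frac{\mu^2}{|k+\alpha|^2}\Big)-\frac{\mu^2}{1+|k|^2}\Big]\\
 &=c\mu^2+\int_0^\infty\Big[\frac{1-e^{-\mu^2t}}{t}\,\Theta_t(\alpha)-\mu^2e^{-t}\Theta_t(0)\Big]dt .
\end{align*}
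Comparison of Fourier coefficients shows that $4\pi G(\alpha/2\pi)=\int_0^\infty(\Theta_t(\alpha)-\frac1{4\pi t})\frac{dt}t$. Differentiation in $\mu^2$ shows that $\int_0^\infty[(1-e^{-\mu^2t})t^{-2}-\mu^2e^{-t}t^{-1}]dt=\mu^2-\mu^2\log\mu^2$. Together,
\begin{equation}\label{e:logD}
 \log\big(e^{-4\pi G(\alpha/2\pi)}D_\alpha(\mu,0)\big)
 =-\frac{\mu^2}{2\pi}\log\mu+c_2\mu^2-\int_0^\infty e^{-\mu^2t}\Big(\Theta_t(\alpha)-\frac1{4\pi t}\Big)\frac{dt}t .
\end{equation}
By \eqref{e:theta}, the last integral tends to $0$ as $\mu\to\infty$, uniformly in $\alpha$.

The product of the nonzero eigenvalues of the graph Laplacian on $\Z_n^2$ is
\[
 {\det}'=n^2\eta^4e^{cn^2}(1+o(1)),
\]
see \cite{DD,CJK}. The normalized zero mode $n\bar\varphi$ ranges over an interval of length $2\pi n$, so
\[
 Z_n^0(0)=2\pi n\,(8\pi^2)^{(n^2-1)/2}({\det}')^{-1/2}=\frac{e^{c_1n^2}}{\sqrt2\,\eta^2}(1+o(1)).
\]
In $Z^0_n(\mu)=Z_n^0(0)\,\Xi_n(\mu,0|0)$ the constant $\sqrt2\eta^2$ cancels against that in \eqref{e:det}. Now \eqref{e:logD} proves (i).

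\step{Proof of item (iv)}
For $f$ of mean zero, the Cameron--Martin formula gives
\begin{equation}\label{e:CM}
 \avg{e^{\int f\varphi}}^0=e^{2\pi\int f(-\Delta_n)^{-1}f}\ \frac{\Xi_n(\mu,4\pi i(-\Delta_n)^{-1}f|0)}{\Xi_n(\mu,0|0)} .
\end{equation}
The ratio is at most one by \eqref{e:gas}. Expanding the interaction in $\avg{e^{ik\bar\varphi}}^0$ likewise gives a series of nonnegative terms.

\step{Proof of items (ii) and (iii)}
By \eqref{e:CM},
\begin{equation}\label{e:twopoint}
 \avg{|\hat\varphi(p)|^2}^0=\frac{4\pi}{\omega_n(p)}-\Big(\frac{4\pi}{\omega_n(p)}\Big)^2S_n(p),\qquad
 S_n(p)=\sum_{f}\frac{\partial_t^2\,\Xi_n(\mu,tf|0)|_{t=0}}{\Xi_n(\mu,0|0)},
\end{equation}
where $f$ runs over $\cos(p\cdot x)$ and $\sin(p\cdot x)$. These functions have $C^{1/2}$ norm $O(|p|^{1/2})$, and $\Xi(\mu,0|0)>0$. Thus Proposition~\ref{prop:uv} and Cauchy's estimate give $|S_n(p)|\le C_\mu|p|$ uniformly in $n$.

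To find $\lim_nS_n(p)$ we differentiate \eqref{e:det}. Let $B=\mu K_\alpha$ and $R=(1+BB^*)^{-1}$, with multipliers $b_k$ and $R_k$, and let $X=(e^{tf}Be^{-tf}-B)B^*$. The commutator $[f,B]$ has entries $O(|k|^{-2})$ on two diagonals, so $X$ is trace class. Approximating $B^*$ by Fej\'er means shows that $\Tr X=\mu^2(\tau_\alpha(tf)-\tau_\alpha(0))$. Therefore $D_\alpha(\mu,tf)/D_\alpha(\mu,0)=\det(1+RX)$. Its first derivative at $t=0$ vanishes. Its second derivative is
\begin{align*}
 \Tr R[f,[f,B]]B^*-\Tr(R[f,B]B^*)^2
 &=\sum_{k,l}|f_{kl}|^2\big[2R_k\bar b_k(b_k-b_l)+R_kR_l\bar b_k\bar b_l(b_k-b_l)^2\big]\\
 &=\sum_{k,l}|f_{kl}|^2R_kR_l|b_k-b_l|^2,
\end{align*}
where the last step symmetrizes the first term in $k,l$. Summing over the two choices of $f$ gives
\[
 S^\alpha(p)=\sum_k\frac{\mu^2|p|^2}{(\mu^2+|k+\alpha|^2)(\mu^2+|k+\alpha+p|^2)},
\]
and $\lim_nS_n(p)$ is the average of $S^\alpha(p)$ under a probability measure in $\alpha$. With a Feynman parameter,
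\[
 S^\alpha(p)=\mu^2|p|^2\int_0^1dx\int_0^\infty te^{-t(\mu^2+x(1-x)|p|^2)}\,\Theta_t(\alpha+xp)\,dt .
\]
For $\mu\ge1$, the error in \eqref{e:theta} is at most $Ce^{-\mu/2}e^{t\mu^2/2}$. Hence, uniformly in $p$,
\begin{equation}
 \lim_nS_n(p)=\frac{|p|^2}{4\pi}J(|p|/\mu)\big(1+O(e^{-\mu/2})\big),\qquad J(s)=\int_0^1\frac{dx}{1+x(1-x)s^2}.
\end{equation}
Since $0\le1-J(s)\le s^2/6$, item (ii) follows from \eqref{e:twopoint}.

For (iii), sum \eqref{e:twopoint} over $p\ne0$. The first terms give the standard asymptotics
\begin{equation}\label{e:G0}
 \sum_{p\ne0}\frac{4\pi}{\omega_n(p)}=2\log n+c+o(1).
\end{equation}
The second terms are dominated by $C_\mu|p|^{-3}$, so their sum converges as $n\to\infty$. For $\mu\geq 1$ the limit is $(1+O(e^{-\mu/2}))\sum_{p\ne0}4\pi|p|^{-2}J(|p|/\mu)$. The function $(J(s)-\mathbf 1_{s\le1})/s^2$ is bounded and is $O(s^{-3})$ at infinity. By Riemann sum approximation the limit is thus $2\log\mu+c'+o(1)$ as $\mu\to\infty$. This proves (iii). \qed

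\section{The gauge theory on one large torus}\label{sec:torus}

Splitting $\int(\varphi-\theta)^2=Q+(\bar\varphi-\theta)^2$ gives, for every observable $O$,
\begin{equation}\label{e:unfold}
 Z_n(\theta)\avg{O}_\theta=Z^0_n(\mu)\Big\langle e^{-\kappa Q/2}\sum_{k\in\Z}O(\varphi+2\pi k)\,e^{-\kappa(\bar\varphi+2\pi k-\theta)^2/2}\Big\rangle^0 .
\end{equation}
We evaluate this for fixed $\kappa$ and large $\mu$. Except in Section~\ref{sec:rp}, limits and $o(1)$ in this section refer to $n\to\infty$ along powers of two, followed by $\mu\to\infty$. That is, $X=o(1)$ means $\lim_{\mu}\limsup_n|X|=0$.

If $2\ell$ divides $n$, we tile the torus by closed squares of side $\ell$, called \emph{blocks}; neighboring blocks share a side. We write $\varphi_B$ for the average of $\varphi$ over a block or a side $B$. Averages use trapezoidal weights, so that $\bar\varphi$ is the mean of the block averages.

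\begin{proposition}\label{prop:conc}
The following hold under $\avg{\cdot}^0$.

\smallskip\noindent(i) If $n/\ell$ is fixed, then $\varphi_B-\bar\varphi\to0$ in $L^2$ for each block and each side $B$.

\smallskip\noindent(ii) $e^{i\bar\varphi}\to1$ in probability.

\smallskip\noindent(iii) $e^{-sY}\to1$ in $L^2$ for each $s>0$.
\end{proposition}

Define $\mathsf p_*=\mathsf p(m\epsilon)-\frac12(g\epsilon/2\pi)^2\mathsf q(m\epsilon)$. This does not depend on the size of the torus, and $n^2\mathsf p_*=n^2\mathsf p(\mu/n)-\frac\kappa2\mathsf q(\mu/n)$.

\begin{corollary}\label{cor:torus}
Uniformly in $\theta$ and for $\kappa$ in compact subsets of $(0,\infty)$,
\begin{equation}
 \log Z_n(\theta)=n^2\mathsf p_*+\log\sum_{k\in\Z}e^{-\kappa(\theta-2\pi k)^2/2}+o(1).
\end{equation}
With the same uniformity, for $\ell=n/2$ and any $\delta>0$, the probability under $\avg\cdot_\theta$ that all block and side averages lie within $\delta$ of a common point of $2\pi\Z$ is $1-o(1)$.
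\end{corollary}

\begin{proof}
Insert Proposition~\ref{prop:massless}(i) and Proposition~\ref{prop:conc} in \eqref{e:unfold}. For the uniformity, note that $|e^{-\kappa Y/2}-1|$ is increasing in $\kappa$, and that the Gaussian sum is a continuous positive function of $\kappa$ and of $\bar\varphi-\theta$ modulo $2\pi$.
\end{proof}

\subsection{Comparison of tori and the free energy}\label{sec:rp}

Let $U\ge0$ be a function of the field in a block, invariant under the symmetries of the square. Write $Z_n[U]=\int e^{-H}\prod_BU(\varphi|_B)\,d\varphi$, where the product is over all blocks and the integral is over all real fields.

\begin{lemma}\label{lem:rp}
Fix $\epsilon,m,g,\theta$.

\smallskip\noindent(i) If $g>0$, then $n^{-2}\log Z_n(\theta)$ is nonincreasing in $n$.

\smallskip\noindent(ii) If $g\ge0$, then $Z_{2j\ell}[U]\le Z_{2\ell}[U]^{j^2}$ for all integers $j\ge1$.
\end{lemma}

\begin{proof}
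Since $T_a\ge0$, the quantity $(\Tr T_a^b)^{1/b}$ is nonincreasing in $b$. Applying this in both directions gives (i). For (ii), fix a circumference divisible by $2\ell$. Let $A$ be the transfer kernel across one row of blocks, including the factors $U$, with the terms of $H$ on the two boundary lines given half weight. The torus of height $2j\ell$ has weight $\Tr(AA^*)^j\le(\Tr AA^*)^j$. Again apply this in both directions.
\end{proof}

\begin{lemma}\label{lem:free}
For $m,g,L>0$ the limit
\[
 \mathsf f_L(\theta)=L^{-2}\lim_{n\to\infty,\ \epsilon=L/n}\big[\log Z_n(\theta)-n^2\mathsf p_*\big]
\]
exists in $\R$. It is nonincreasing and bounded below in $L$.
\end{lemma}

\begin{proof}
With $M^2=4\pi\kappa$, Gaussian integration gives
\[
 Z_n(\theta)=Z_n^0(0)\,(2\pi\kappa)^{-1/2}\prod_{p\ne0}\Big(1+\frac{M^2}{\omega_n(p)}\Big)^{-1/2}\,\Xi_n(\mu,i\theta|M).
\]
By \eqref{e:G0} and Proposition~\ref{prop:uv}, $Z_n(\theta)e^{-n^2\mathsf p_*}$ converges to a continuous function of $L$. Keeping one term of the sum in \eqref{e:unfold},
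\begin{equation}\label{e:lower}
 Z_n(\theta)e^{-n^2\mathsf p_*}\ge Z_n^0(\mu)e^{-n^2\mathsf p(\mu/n)}\,e^{-\kappa\pi^2/2}\avg{e^{-\kappa Y/2}}^0 .
\end{equation}
By Jensen's inequality and Proposition~\ref{prop:massless}(i) and (iii), the limit is therefore positive, and $\liminf_{L\to\infty}\mathsf f_L\ge-g^2/8$. Lemma~\ref{lem:rp}(i) gives $\mathsf f_{L'}\le\mathsf f_L$ when $L'/L\ge1$ is rational, and continuity extends this to all $L'\ge L$.
\end{proof}

\subsection{Zero mode and Wick square -- proof of Proposition~\ref{prop:conc}}

\step{Proof of item (i)}
The Fourier transform of the averaging weight is bounded by $C/(1+|p_i|)$ for $i=1$ or for $i=2$. By translation invariance,
\[
 \avg{(\varphi_B-\bar\varphi)^2}^0\le C\sum_{p\ne0}\frac{\avg{|\hat\varphi(p)|^2}^0}{(1+|p_i|)^2}.
\]
By \eqref{e:gaussdom} the numerator is at most $C|p|^{-2}$, which gives a summable majorant. Each term is $o(1)$ by Proposition~\ref{prop:massless}(ii).

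\step{Tails of $Y$}
Apply Lemma~\ref{lem:free} with $m=1$ and $g=2\pi$, so that $\kappa=\mu^2=L^2$. The bound $\mathsf f_L\le\mathsf f_1$ and \eqref{e:lower} give $\limsup_n\avg{e^{-\mu^2Y/2}}^0\le e^{C\mu^2}$ for large $\mu$. By Jensen's inequality,
\begin{equation}\label{e:lowertail}
 \limsup_n\avg{e^{-sY}}^0\le e^{2Cs}\qquad(0\le s\le\mu^2/2).
\end{equation}
For the upper tail, fix $\delta\in(0,1)$ and write $Y=Q'+Y'$ with $Q'=\sum_{0<|p|\le\delta\mu}|\hat\varphi(p)|^2$. By Proposition~\ref{prop:massless}(ii), $\lim_n\avg{Q'}^0\le C\delta^2$. Integrating \eqref{e:gaussdom} over Gaussian $f$ and using \eqref{e:G0}, for $\delta\mu$ large,
\[
 \limsup_n\avg{e^{Y'}}^0\le\limsup_n\ e^{-\mathsf q(\mu/n)}\prod_{|p|>\delta\mu}\Big(1-\frac{8\pi}{\omega_n(p)}\Big)^{-1/2}\le C\delta^{-2}.
\]
Thus $\avg{(Y-R)_+}^0\le C\delta^2+C\delta^{-2}e^{-R}+o(1)$, and therefore
\begin{equation}\label{e:uppertail}
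 \lim_{R\to\infty}\limsup_\mu\limsup_n\avg{(Y-R)_+}^0=0 .
\end{equation}

\step{A reverse H\"older inequality}
Let $h\ge0$ be continuous and $2\pi$-periodic with a zero $s_0$, let $t\ge0$, and let $j$ be a power of two. Indicating the parameters of the torus by subscripts, we claim that
\begin{equation}\label{e:reverse}
 \avg{h(\bar\varphi)^{j^2}e^{-j^2tY}}^0_{jn,j\mu}\le\big(\avg{h(\bar\varphi)e^{-tY}}^0_{n,\mu}\big)^{j^2}+o(1).
\end{equation}
The two tori have the same $m\epsilon$. Let $\chi=h^{1/4}\mathbf 1_{[s_0,s_0+2\pi]}$, which is continuous. Apply Lemma~\ref{lem:rp}(ii) with $g=0$, $\ell=n/2$ and
\[
 U=\chi(\varphi_B)\exp\Big[-\frac t4\big((\varphi^2)_B-\varphi_B^2-\mathsf q(m\epsilon)\big)\Big].
\]
If $V$ is the mean of $(\varphi_B-\bar\varphi)^2$ over the $4j^2$ blocks, then
\[
 Z_{jn}[U]=Z^0_{jn}(j\mu)\Big\langle e^{-j^2t(Y-V)}\sum_{k\in\Z}\prod_B\chi(\varphi_B+2\pi k)\Big\rangle^0_{jn,j\mu}.
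\]
At most one term of the sum is nonzero, and in that case $V\le4\pi^2$. By item (i) and \eqref{e:lowertail}, the expectation equals the left-hand side of \eqref{e:reverse} up to $o(1)$. The same applies with $j=1$. Finally, $Z^0_{jn}(j\mu)/Z_n^0(\mu)^{j^2}\to1$ by Proposition~\ref{prop:massless}(i). This proves \eqref{e:reverse}.

\step{Proof of item (ii)}
Take $t=0$ and $h(s)=1-\cos ks$. By Proposition~\ref{prop:massless}(iv), the right-hand side of \eqref{e:reverse} is at most $1+o(1)$. Under any limit law of $\bar\varphi$ modulo $2\pi$, the $L^{j^2}$ norm of $1-\cos k\bar\varphi$ is therefore at most one, for arbitrarily large $j$. Hence this law is supported on $\{s:\cos ks\ge0\text{ for all }k\}=\{0\}$.

\step{Proof of item (iii)}
Take $h=(1+\cos)/2$ and $t=s/j^2$. By item (ii), \eqref{e:lowertail} and \eqref{e:reverse},
\[
 \avg{e^{-sY}}^0_{jn,j\mu}\le\big(\avg{e^{-sY/j^2}}^0_{n,\mu}\big)^{j^2}+o(1)\le\exp\avg{\phi_j(sY)-sY}^0_{n,\mu}+o(1),
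\]
where $\phi_j(y)=j^2(e^{-y/j^2}-1)+y$. For $y\le0$ we have $\phi_j(y)\le Ce^{-2y}/j^2$. For $y\ge0$ and any $R>0$ we have $\phi_j(y)\le R^2/j^2+(y-R)_+$. Use \eqref{e:lowertail}, \eqref{e:uppertail} and $\avg Y^0=o(1)$, and let $j\to\infty$ and then $R\to\infty$. This gives $\avg{e^{-sY}}^0\le1+o(1)$, and Jensen's inequality gives the reverse bound. Applying this to $s$ and $2s$ proves convergence in $L^2$. \qed

\section{From one torus to infinite volume}\label{sec:infvol}

Let $\delta>0$ be small. In this section all constants are absolute. Let $L_1\in2^\Z$ be determined by $(gL_1/2\pi)^2\in[1/\delta,4/\delta)$. Then $mL_1\to\infty$ as $m/g\to\infty$. Put $n=L_1/\epsilon$ and $\kappa_a=(ga\epsilon/2\pi)^2$. By Corollary~\ref{cor:torus} there is $r(\delta)<\infty$ such that, for $m/g\ge r(\delta)$, all sufficiently small $\epsilon\in2^\Z$, and $a\in\{n,2n\}$:
\begin{itemize}
\item[(A)] For all $\theta$, one has $|\log Z_a(\theta)-a^2\mathsf p_*-\log\sum_ke^{-\kappa_a(\theta-2\pi k)^2/2}|\le\delta$.
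\item[(B)] For $\theta=\pi$, with probability at least $1-\delta^2$, the averages of $\psi=\varphi-\pi$ over the four blocks of side $a/2$ and over their sides are all $\ge\pi-\delta$ or all $\le-\pi+\delta$.
\end{itemize}
We fix such $m,g,\epsilon$. From now on $a$ and $b$ range over $\{n,2n,4n,\dots\}$ and $L=a\epsilon$. Let
\[
 \Delta_\theta(a)=4\log Z_a(\theta)-\log Z_{2a}(\theta).
\]

\begin{proposition}\label{prop:pi}
Let $\theta=\pi$. If $\delta$ is small enough, then for all $a$ the bounds of Theorem~\ref{thm:weak}(iii) hold with $L_\pi=L_1$, and $\Delta_\pi(a)=3\log2+O(\delta)$.
\end{proposition}

\begin{proposition}\label{prop:lro}
If $\delta$ is small enough, then on every torus of side $a$ and uniformly in $|t|\le32$,
\begin{equation}\label{e:lro}
 \avg{\,\big||\bar\psi|-\pi\big|\,}_\pi\le C\sqrt\delta,\qquad \log\avg{e^{t\bar\psi}}_\pi=\log\cosh\pi t+O(\sqrt\delta).
\end{equation}
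\end{proposition}

\begin{proposition}\label{prop:theta}
If $\delta$ is small enough, then for $|\theta|<\pi$ there is a length $L_\theta$, independent of $\epsilon$ and bounded on compact subsets of $(-\pi,\pi)$, such that for $L\ge L_\theta$,
\begin{equation}
 e^{-L(E_1-E_0)}\le\Delta_\theta(a)\le e^{-L/L_\theta}.
\end{equation}
\end{proposition}

\subsection{The doubling criterion}

The next lemma and its proof are those of \cite[Section~2]{OAI}, with different constants. We include the proof since we apply it to a sum of partition functions.

\begin{lemma}\label{lem:doubling}
Suppose that $\cZ(a,b)=\cZ(b,a)=\sum_i\lambda_i(a)^b\in(0,\infty)$ for $a,b\in\{a_0,2a_0,4a_0,\dots\}$, where $\lambda_0(a)\ge\lambda_1(a)\ge\dots\ge0$. Put
\[
 \Delta(a)=4\log\cZ(a,a)-\log\cZ(2a,2a),\qquad\rho(a,b)=\sum_{i\ge1}\big(\lambda_i(a)/\lambda_0(a)\big)^b .
\]
If $\Delta(a_0)\le10^{-3}$, then for all $a$,
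\[
 0\le\Delta(a)\le\min\{\Delta(a_0),10^{-2-a/a_0}\},\qquad\rho(a,a)\le\Delta(a),\qquad\rho(2a,a)\le2\Delta(a).
\]
\end{lemma}

\begin{proof}
Let $u(a,b)=2\log\cZ(a,b)-\log\cZ(a,2b)\ge0$. Then $\Delta(a)=2u(a,a)+u(2a,a)$. From $\cZ(a,2b)\le\lambda_0(a)^b\cZ(a,b)$ we get $\rho(a,b)\le e^{u(a,b)}-1$. Hence, if $u(a,b)\le1$,
\[
 u(a,2b)\le2\rho(a,2b)\le2\rho(a,b)^2\le8u(a,b)^2 .
\]
Suppose $\Delta=\Delta(a)\le10^{-3}$. Then $u(2a,2a)\le8\Delta^2$. Since $\cZ(4a,a)\le\cZ(2a,a)^2$, we have $u(4a,a)\le2u(2a,a)+u(2a,2a)\le3\Delta$, and so $u(4a,2a)\le72\Delta^2$. Thus $\Delta(2a)\le100\Delta^2$. The bounds on $\Delta$ follow by induction, and those on $\rho$ from $\rho\le e^u-1$.
\end{proof}

\subsection{Two ground states -- proof of Proposition~\ref{prop:pi}}

For signs $\sigma,\tau$, let $Z_{a,b}^{\sigma\tau}$ be the partition function with $\psi$ periodic $(+)$ or antiperiodic $(-)$ in the two directions. Let $T_a^\pm$ be the transfer matrices of the periodic and antiperiodic circle. They commute with the involution $\mathsf C$ induced by $\psi\mapsto-\psi$, and
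\[
 Z^{\sigma+}_{a,b}=\Tr(T_a^\sigma)^b,\qquad 0\le Z^{\sigma-}_{a,b}=\Tr\mathsf C(T_a^\sigma)^b\le Z_{a,b}^{\sigma+},\qquad Z_{a,b}^{\sigma\tau}=Z_{b,a}^{\tau\sigma}.
\]
Therefore $\cZ(a,b)=\frac12\sum_{\sigma,\tau}Z_{a,b}^{\sigma\tau}$ is symmetric, and it is the trace of $(T_a^+\oplus T_a^-)^b$ on even functions. We use the notation of Lemma~\ref{lem:doubling} for this $\cZ$, with $a_0=n$.

\step{The initial scale}
Let $a\in\{n,2n\}$, and let $K$ be the kernel of $(T_a^+)^{a/2}$. Let $D$ be the set of pairs of rows $(\psi,\psi')$ whose averages have opposite signs. For almost every pair, either $(\psi,\psi')\in D$ or $(\psi',-\psi)\in D$. By the Cauchy--Schwarz inequality and (B),
\[
 Z^{+-}_{a,a}=\iint K(\psi,\psi')K(\psi',-\psi)\le2\|K\mathbf 1_D\|_{L^2}\|K\|_{L^2}\le2\delta Z_a(\pi).
\]
As $Z_{a,a}^{--}\le Z^{-+}_{a,a}=Z^{+-}_{a,a}$, it follows that
\begin{equation}\label{e:half}
 \cZ(a,a)=\tfrac12Z_a(\pi)(1+O(\delta)).
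\end{equation}
By (A) and $\kappa_a\ge1/\delta$, we have $Z_a(\pi)=2e^{a^2\mathsf p_*-\kappa_a\pi^2/2}(1+O(\delta))$. The exponent is proportional to $a^2$, so $\Delta(n)=O(\delta)$ and Lemma~\ref{lem:doubling} applies.

\step{The even and the antiperiodic sectors}
Now let $a$ be arbitrary, and write $\Delta=\Delta(a)$ and $\lambda_0=\lambda_0(a)$. On the square torus, the even traces of $T_a^-$ and $T_a^+$ satisfy
\[
 \tfrac12(Z^{-+}+Z^{--})\le Z^{-+}=Z^{+-}\le\tfrac12(Z^{++}+Z^{+-}).
\]
Since $\rho(a,a)<1$, the eigenvalue $\lambda_0$ must belong to $T_a^+$. By the Perron--Frobenius theorem the top eigenfunctions of $T_a^\pm$ are even. Hence $\lambda_0=e^{-\epsilon E_0}$ and
\[
 e^{-L(E_0^--E_0)}\le\rho(a,a)\le\Delta\le10^{-2-L/L_1}.
\]
The same bound holds for the even excited states of $T_a^+$. Furthermore,
\begin{equation}\label{e:anti}
 Z^{-+}_{a,b}\le2\rho(a,b)\,\cZ(a,b)\qquad\text{for all }a,b.
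\end{equation}
In particular \eqref{e:half} holds for all $a$, which gives $\Delta_\pi(a)=3\log2+O(\delta)$.

\step{The odd sector}
Let $1\ge o_0\ge o_1\ge\cdots$ be the eigenvalues of $(T_a^+/\lambda_0)^a$ on odd functions. The odd trace of $(T_a^+)^b$ is its even trace minus $Z^{+-}_{a,b}$. By \eqref{e:anti},
\[
 Z_{a,2a}^{+-}=Z_{2a,a}^{-+}\le4\Delta\,\cZ(a,2a)\le5\Delta\lambda_0^{2a}.
\]
Taking $b=a$ and $b=2a$, we obtain $\sum_io_i\le1+\Delta$ and $\sum_io_i^2\ge1-5\Delta$. Therefore $o_0\ge1-6\Delta$ and $o_1\le7\Delta$. Thus $E_1$ is the lowest odd level, $L(E_1-E_0)\le7\Delta$, and $e^{-L(E_2-E_0)}\le7\Delta$. Since $7\Delta\le e^{-L/L_1}$, the proof is complete. \qed

\subsection{Long range order -- proof of Proposition~\ref{prop:lro}}

Tile the torus of side $a$ by $N^2$ blocks of side $n/2$. Call a block \emph{good} if the averages of $\psi$ over it and over its four sides are all $\ge\pi-\delta$ or all $\le-\pi+\delta$. Otherwise call it \emph{bad}. By Proposition~\ref{prop:pi},
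\[
 \log Z_n(\pi)-\frac4{N^2}\log Z_a(\pi)=\sum_{k\ge0:\,2^kn<a}4^{-k-1}\Delta_\pi(2^kn)\le1 .
\]
The measure is reflection positive across lines of sites. The chessboard estimate \cite{FILS} bounds the probability that $k$ given blocks are bad by the $k/N^2$-th power of the probability that all blocks are bad. By Lemma~\ref{lem:rp}(ii) and (B), this is
\[
 \Big(\frac{Z_a[\mathbf 1_{\rm bad}]}{Z_a(\pi)}\Big)^{k/N^2}\le\Big(e\,\frac{Z_n[\mathbf 1_{\rm bad}]}{Z_n(\pi)}\Big)^{k/4}\le(2\sqrt\delta)^k .
\]

Good blocks that share a side have the same sign. Suppose two blocks $B,B'$ are not joined by a path of good blocks. Then there is a cluster of $k\ge1$ bad blocks, connected through sides or corners, within distance $k$ of $B$ or $B'$. Indeed, a cluster with $k\ge N/2$ is automatically that close, and if there is none, some cluster contains or surrounds $B$ or $B'$. There are at most $C^k$ possible clusters of size $k$. Hence, with probability at least $1-C\sqrt\delta$, the blocks $B$ and $B'$ are good and have the same sign.

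Let $\Phi$ be the projection of $\R$ onto $[-\pi+\delta,\pi-\delta]$. Both $\Phi(\psi_B)$ and $\psi_B-\Phi(\psi_B)$ are centered increasing functions of the field. The FKG inequality for ferromagnetic lattice fields \cite[Chapter~VIII]{Sim74} gives
\[
 \avg{\psi_B\psi_{B'}}_\pi\ge\avg{\Phi(\psi_B)\Phi(\psi_{B'})}_\pi\ge\pi^2-C\sqrt\delta .
\]
Averaging over $B$ and $B'$ yields $\avg{\bar\psi^2}_\pi\ge\pi^2-C\sqrt\delta$.

For an upper bound, a change of $\theta$ is an exponential tilt of $\bar\varphi$, so
\begin{equation}\label{e:tilt}
 \log\avg{e^{t\bar\varphi}}_\theta=\int_0^t\avg{\bar\varphi}_{\theta+s/\kappa_a}\,ds .
\end{equation}
The mean $\avg{\bar\varphi}_\theta$ is increasing in $\theta$, and by symmetry it equals $\theta$ when $\theta\in\pi\Z$. Thus $\avg{e^{t\bar\psi}}_\pi\le e^{\pi|t|}$ for $|t|\le\pi\kappa_a$. Since $\kappa_a\ge1/\delta$, the probability that $|\bar\psi|>\pi+x$ is at most $2e^{-\pi x/\delta}$. Hence $\avg{(\bar\psi^2-\pi^2)_+}_\pi\le C\delta$, and so $\avg{|\bar\psi^2-\pi^2|}_\pi\le C\sqrt\delta$. This proves the first claim. The second follows from the first, the tail bound and the symmetry of $\bar\psi$. \qed

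\subsection{Uniqueness away from $\theta=\pi$ -- proof of Proposition~\ref{prop:theta}}

By symmetry we may assume $0\le\theta<\pi$. Let $a_0$ be the smallest $a$ with $\kappa_a(\pi-\theta)\ge2$. Put $t=\kappa_{a_0}(\pi-\theta)$ and $L_\theta=a_0\epsilon$. This length does not depend on $\epsilon$ and is bounded for $\theta$ away from $\pi$. By Lemma~\ref{lem:doubling}, applied to $Z_{a,b}(\theta)$, it suffices to show $\Delta_\theta(a_0)\le10^{-3}$.

Suppose $a_0=n$. For every $k\in\Z$ we have $\frac12\kappa_n[(\theta-2\pi k)^2-\theta^2]\ge2\pi tk^2$. Hence (A) gives
\[
 \Delta_\theta(n)\le5\delta+4\log\sum_ke^{-4\pi k^2}\le5\delta+10^{-4}.
\]

Suppose $a_0>n$. Then $2\le t<8$. We use the identity
\begin{equation}\label{e:shift}
 Z_a(\theta)=Z_a(\pi)\,e^{-\kappa_a(\theta-\pi)^2/2}\avg{e^{\kappa_a(\theta-\pi)\bar\psi}}_\pi .
\end{equation}
The middle factor cancels in $\Delta_\theta$. Propositions~\ref{prop:pi} and~\ref{prop:lro} give
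\[
 \Delta_\theta(a_0)=\log\frac{8\cosh^4\pi t}{\cosh4\pi t}+O(\sqrt\delta)\le4e^{-4\pi}+O(\sqrt\delta).
\]
In both cases $\Delta_\theta(a_0)\le10^{-3}$ for small $\delta$, uniformly in $\theta$. \qed

\section{Proof of main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:transition}}

By Lemma~\ref{lem:free}, $\mathsf f_L$ decreases to a finite limit $\mathsf f_\infty$, so $\cE(\theta)=\mathsf f_\infty(0)-\mathsf f_\infty(\theta)$ exists. Evenness and periodicity hold for $Z_n$. Since $Z_n$ depends only on $n,\theta,mL,gL$, the function $\cE/g^2$ depends only on $\theta$ and $m/g$. By \eqref{e:shift},
\[
 \Pi(h):=\lim_{L}\lim_n\frac1{L^2}\log\avg{e^{hL^2\bar\psi}}_\pi=\frac{2\pi^2h^2}{g^2}+\cE(\pi)-\cE\Big(\pi+\frac{4\pi^2h}{g^2}\Big).
\]
The function $\Pi$ is even and convex. This gives the convexity statement, and also
\[
 \Pi'(0+)=2\pi F_*/g\ge0 .
\]

\step{Monotonicity}
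The measure tilted by $e^{hL^2\bar\psi}$, with $h\ge0$, is a ferromagnet in $\psi$ with an even single site potential and a nonnegative field. By Griffiths' second inequality \cite[Chapter~VIII]{Sim74}, $\psi_x$ and $\psi_y^2$ have nonnegative covariance. So the tilted mean of $\bar\psi$ is nonincreasing in $g$ at fixed $m$ and $h$. Integrating in $h$, the same holds for $\Pi(h)$, and hence for $\Pi'(0+)$. Thus $F_*/g$ is nondecreasing in $m/g$.

\step{Strong coupling}
The field $\psi/\sqrt{4\pi}$ is the lattice sine-Gordon field of \cite[Section~1.3]{BB}, with $\beta=4\pi$, mass $g/\sqrt\pi$ and coupling constant $c_*m$. It is proved there that, if $m/g$ is small enough and $gL\ge\sqrt\pi$, its log-Sobolev constant for the $L^2$ gradient is at least $g^2/\pi-O(gm)$, uniformly in $\epsilon$ and $L$. Herbst's argument gives $\Pi(h)\le Ch^2/g^2$. Hence $F_*=0$ for small $m/g$.

\step{Weak coupling}
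Let $m/g\ge r(\delta)$. By \eqref{e:lro} and symmetry, $\bar\psi\ge\pi-C\sqrt\delta$ with probability at least $\frac14$, for all large $L$ and small $\epsilon$ in $2^\Z$. Thus $\Pi(h)\ge(\pi-C\sqrt\delta)h$ for $h\ge0$. On the other hand, $\Pi'(0+)\le\pi$ by \eqref{e:tilt}. Hence $F_*/g\to\frac12$ as $m/g\to\infty$.

It follows that $r_c=\inf\{m/g:F_*>0\}$ is positive and finite and has the stated properties. \qed

\subsection{Proof of Theorem~\ref{thm:weak}}

Items (ii), (iii) and (iv) are Propositions~\ref{prop:theta}, \ref{prop:pi} and~\ref{prop:lro}, with $\delta$ chosen small enough. For (i), let $I\subset(-\pi,\pi)$ be a compact interval. Letting $\epsilon\to0$ in Proposition~\ref{prop:theta} gives $0\le\mathsf f_L-\mathsf f_{2L}\le Ce^{-cL}$ on $I$, for large $L\in2^\Z$.

By \eqref{e:tilt}, $\avg{e^{t\bar\varphi}}_\theta\le e^{2\pi|t|}$ for $|\theta|\le\pi$ and $|t|\le\pi\kappa$. For $\kappa\ge1$, each cumulant of $\bar\varphi$ is therefore bounded uniformly in $\epsilon$ and $L$. Since derivatives in $\theta$ produce these cumulants, $|\partial_\theta^k\log Z_n|\le C_k\kappa^k$ for $k\geq1$. Thus $\mathsf f_L$ is smooth, with $|\partial^k_\theta\mathsf f_L|\le C_kL^{2k}$.

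By the Landau--Kolmogorov interpolation inequality, every derivative of $\mathsf f_L-\mathsf f_{2L}$ is exponentially small in $L$ on $I$. The telescoping series for $\mathsf f_\infty$ therefore converges in $C^k(I)$ for every $k$. \qed

\appendix
\section{Renormalized potential -- proof of Proposition~\ref{prop:uv}}\label{app:uv}

We follow \cite{BK,BB,BW}. Since we need complex sources and a counterterm that does not depend on the size of the torus, we give the argument, which is short at $\beta=4\pi$. Constants are uniform in $n$ and for bounded $M$.

\subsection{Covariance estimates}

Let $P_s$ be the heat kernel of the infinite grid $n^{-1}\Z^2$, as a density, and let $p_s$ be its periodization on $\Omega_n$. We use the local limit theorem and the following standard random walk estimates, see for example \cite{LL}. With $\hat s=s+n^{-2}$, $j\in\{0,1\}$ and $y\in\Z^2\setminus\{0\}$,
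\begin{gather}
 |\nabla^jP_s(x)|\le C\hat s^{-1-j/2}e^{-c|x|/\sqrt{\hat s}},\qquad P_s(x)\le P_s(0)=\frac{1+O(1/n^2s)}{4\pi s},\label{e:heat}\\
 \mathfrak a(y):=4\pi\int_0^\infty(P_s(0)-P_s(y/n))\,ds=2\log|y|+2\gamma+\log8+O(|y|^{-2}).\label{e:potential}
\end{gather}
Put $\dot C_s=4\pi e^{-M^2s}p_s$ and $C_t=\int_0^t\dot C_s\,ds$. For $t\le1$ and $0\ne x\in\Omega_n$, \eqref{e:heat} implies
\begin{gather}
 \|\dot C_t\|_{L^1}\le4\pi,\qquad\|\dot C_t(\cdot+x)-\dot C_t\|_{L^1}\le C\chi_t(x)^2,\qquad\chi_t(x):=\min\{1,|x|/\sqrt t\}^{1/2},\label{e:L1}\\
 C_t(0)\ge\log(n^2t)-C,\qquad C_t(x)\le\log(1+t/|x|^2)+C.\label{e:Ct}
\end{gather}
For fixed $t$, both $C_t(0)-2\log n$ and $C_t(x)$, $x\neq0$, converge as $n\to\infty$. Moreover, for $x\in[-\frac12,\frac12)^2$,
\begin{equation}\label{e:rn}
 C_t(0)-C_t(x)=\mathfrak a(nx)-r_n(x),\qquad|r_n(x)|\le C(t)|x|,
\end{equation}
and $r_n$ converges pointwise. Indeed, $r_n$ consists of the part $s>t$ of \eqref{e:potential}, the correction from the factor $1-e^{-M^2s}$, and the periodic images. Each is controlled by the gradient bound in \eqref{e:heat}.

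\subsection{Bounds on the kernels}

Write $\varphi=\varphi'+\varphi''$ with independent summands, where $\varphi'$ has covariance $C_t$. For $M=0$ this holds modulo constants in $2\pi\Z$, with the zero mode of $\varphi''$ uniform. For $\xi_j=(x_j,\sigma_j)$, let $v_t^k(\xi_1,\dots,\xi_k)$ be the joint cumulant of the variables $c_*ne^{i\sigma_j\varphi'(x_j)}$. Then
\[
 v_t^1=c_*ne^{-C_t(0)/2},\qquad v^2_t=(v_t^1)^2\big(e^{-\sigma_1\sigma_2C_t(x_1-x_2)}-1\big).
\]
For $k\ge2$ the cumulants obey the Brydges--Kennedy recursion, see \cite[Lemma~3.3]{BK} or \cite[Appendix~D]{BMW}:
\begin{equation}\label{e:BK}
 v_t^k=-\frac12\sum_{I,J}\int_0^te^{-\frac12\sum_{i,j}\sigma_i\sigma_j(C_t-C_s)(x_i-x_j)}\,\Gamma_s^{I,J}\,v_s^{|I|}(\xi_I)\,v_s^{|J|}(\xi_J)\,ds .
\end{equation}
Here $(I,J)$ runs over ordered partitions of $\{1,\dots,k\}$ into two nonempty sets, and $\Gamma_s^{I,J}=\sum_{i\in I,j\in J}\sigma_i\sigma_j\dot C_s(x_i-x_j)$. The exponential is at most one because $C_t-C_s$ is positive semidefinite.

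Let $\chi_t^I=\chi_t(x_i-x_j)$ if $I=\{i,j\}$ is a neutral pair, and $\chi_t^I=1$ for all other sets $I$. Let $\|v_t^k\|$ be the $L^1$ norm of $\chi_t^{\{1,\dots,k\}}v_t^k$, summed over the charges.

\begin{lemma}\label{lem:kernels}
For $t\le1$ and $k\ge1$, one has $\|v_t^k\|\le k^{k-2}C^kt^{k/2-1}$, and $\chi_t^{\{1,\dots,k\}}v_t^k$ converges in $L^1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{e:Ct}, $v_t^1\le Ct^{-1/2}$. Let $x=x_1-x_2$. For a charged pair, and for a neutral pair with $|x|\ge\sqrt t$, we have $|v_t^2|\le Ct^{-1}\min\{1,C_t(x)\}$. For a neutral pair with $0<|x|\le\sqrt t$ we have $|v_t^2|\le C|x|^{-2}$. Since $\int C_t\le4\pi t$, this proves the bound for $k\le2$, and convergence follows by domination.

Translate all points of $J$ by $y$ and integrate over $y$. By \eqref{e:L1}, $\int|\Gamma_s^{I,J}|\,dy$ is at most $C|I||J|(\chi_s^I)^2$, and also at most $C|I||J|(\chi_s^J)^2$. It is therefore at most $C|I||J|\chi_s^I\chi_s^J$. The kernels are translation invariant, so for $k\ge3$ the recursion gives
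\[
 \|v_t^k\|\le C'\sum_{j=1}^{k-1}\binom kjj(k-j)\int_0^t\|v_s^j\|\,\|v_s^{k-j}\|\,ds .
\]
We have $\sum_{j=1}^{k-1}\binom kjj^{j-1}(k-j)^{k-j-1}=2(k-1)k^{k-2}$, and $(k-1)\int_0^ts^{k/2-2}ds\le4t^{k/2-1}$ for $k\ge3$. By induction, $\|v_t^k\|\le k^{k-2}(8C')^{k-1}C^kt^{k/2-1}$.

Convergence also follows by induction. For fixed $s>0$, the exponential in \eqref{e:BK} and the quotient $\Gamma_s^{I,J}/(\chi_s^I\chi_s^J)$ are bounded uniformly in $n$ and converge almost everywhere. (Set the quotient to zero where the denominator vanishes; the numerator vanishes there too.) So the integrand converges in $L^1(\Omega^k)$ for each $s$. Its norm is $O(s^{k/2-2})$, which is integrable.
\end{proof}

\subsection{The renormalized partition function}

\step{Proof of item (i)}
Given bounds on $|\mu|$ and $\|u\|_{C^{1/2}}$, fix $t$ so small that $\sum_k|\mu|^ke^{k\|u\|_\infty}\|v_t^k\|/k!$ converges geometrically. Put $\zeta=i\varphi''+u$. The expectation over $\varphi'$ is entire in $\mu$ and equals the exponential of its cumulant series wherever that series converges. Thus
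\begin{equation}\label{e:Vt}
 \Xi_n(\mu,u|M)=\E\exp\Big[\sum_{k\ge1}\frac{\mu^k}{k!}\sum_\sigma\int v_t^k(\xi)\,e^{\sum_j\sigma_j\zeta(x_j)}\,dx\Big].
\end{equation}
Let $\mathsf w=(v_t^1)^2(e^{C_t}-1)$. The neutral pairs contribute
\begin{equation}\label{e:pair}
 \mu^2\int\mathsf w+\mu^2\iint\mathsf w(x-y)\big(e^{\zeta(x)-\zeta(y)}-1\big)
\end{equation}
to the exponent. By \eqref{e:rn},
\[
 \int\mathsf w=\sum_{y\in\Z^2\cap[-\frac n2,\frac n2)^2}c_*^2e^{-\mathfrak a(y)}+\int(c_*n)^2e^{-\mathfrak a(nx)}(e^{r_n(x)}-1)\,dx-(v_t^1)^2 .
\]
By \eqref{e:potential} and the choice of $c_*$, we have $c_*^2e^{-\mathfrak a(y)}=(2\pi|y|)^{-2}+O(|y|^{-4})$. So the sum is $\frac1{2\pi}\log n+c+o(1)$. The integrand of the second term is $O(1/|x|)$. Hence $\int\mathsf w-\frac1{2\pi}\log n$ converges.

The nonzero Fourier modes of $\varphi''$ have variance at most $Ce^{-ct|p|^2}$. Therefore $e^{i\varphi''}$, after interpolation, converges in law in the uniform norm. The Lipschitz constant $\Lambda$ of $\varphi''$ has exponential moments of every order, uniformly in $n$. By Lemma~\ref{lem:kernels}, the exponent in \eqref{e:Vt}, without the first term of \eqref{e:pair}, is bounded by $C(1+\Lambda)$ and converges in law. Uniform integrability gives the boundedness and the convergence in (i). The same argument applies along sequences $(\mu_n,M_n)\to(\mu,M)$ with $M>0$, which gives continuity of the limit.

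\step{Proof of item (ii)}
Take $t=1$. By the law of total cumulance, the cumulant of order $k$ for $\varphi$ is a sum over partitions of $\{1,\dots,k\}$. The term of a partition is $\prod_Iv_1^{|I|}(\xi_I)$ times the joint cumulant of the variables $\exp(i\sum_{j\in I}\sigma_j\varphi''(x_j))$, one for each block $I$.

If $k\ge3$, a partition containing a neutral pair has at least two blocks. We may then subtract $1$ from the variable of each such pair without changing the cumulant. This produces a factor $O(|x_i-x_j|)$ for each neutral pair, and Lemma~\ref{lem:kernels} gives convergence in $L^1$.

Finally,
\[
 w_n(x)=(c_*n)^2e^{-\mathfrak a(nx)+r_n(x)}\,\E e^{i\varphi''(x)-i\varphi''(0)} .
\]
This gives the bound $C|x|^{-2}$, the convergence, and the normalization at $0$. The limit is proportional to $e^{4\pi G}$ because the Green's function of $\Omega_n$ converges to $G$ away from $0$. \qed

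\end{document}
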